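\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\proof}{\noindent{\em Proof.~~}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Qo}{Q^{\circ}}
\newcommand{\sub}{\mathbf s}
\newcommand{\super}{\mathbf S}
\newcommand{\Wr}{\operatorname{Wr}}
\title{Classification of immersed hexagonal circle packings\\ on the Riemann sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study immersed (locally univalent) circle packings on the Riemann sphere with the combinatorics of the full hexagonal lattice. Doyle spirals are examples, and the M\"obius-invariant form of Doyle's question asks whether there are others. We show that there are, and we find them all. The packings correspond to the solutions of
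$$\exp(-\Delta_1u)+\exp(-\Delta_2u)+\exp(-\Delta_3u)=1,$$
where the $\Delta_k$ are the second differences in the three lattice directions. Doyle spirals are the quadratic solutions. For any other solution, three half-lines cut the lattice into sectors, and in each sector the growth of $u$ is given by the Toeplitz determinants of a totally positive sequence. Every admissible choice of half-lines and sequences comes from exactly one packing, up to M\"obius maps. The method has parallels with Crooks's proof of the stability of travelling fronts. We first find degenerate states among the limits of an arbitrary solution, and then trap the solution between sub- and supersolutions.
\end{abstract}

\section{Introduction}

Let $d_k=\exp(2\pi i(k-1)/3)$, with $k$ read modulo 3, and let $\Lambda=\Z d_1+\Z d_2$. The neighbours of $v\in\Lambda$ are the six points $v\pm d_k$. By a {\em packing} we mean a family $(D_v)_{v\in\Lambda}$ of closed round discs in the Riemann sphere with the following properties:
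\begin{description}
\item[(P1)] if $v$ and $v'$ are neighbours, then $D_v\cap D_{v'}$ is a single point;
\item[(P2)] the six points of contact on $\partial D_v$ are distinct, and when $\partial D_v$ is traversed once with $D_v$ on the left, they occur in the anticlockwise order of the neighbours of $v$ ({\em immersion condition}).
\end{description}
Discs that are not neighbours may overlap. The locally univalent hexagonal packings of the {\em plane} are the packings for which $\infty$ lies in no disc and no interstice. They include the {\em Doyle spirals}, in which the logarithm of the radius is an affine function of $v$. We count the regular packing as a Doyle spiral.

Doyle asked whether the spirals are the only examples in the plane \cite[Open Question 14.9]{St}. Beardon, Dubejko and Stephenson \cite{BDS} proved this when any two discs coincide or have disjoint interiors. Hua and Zhou \cite{HZ} proved it when the ratios of consecutive radii in one lattice direction are bounded below. The cross-ratio description of packings \cite{HS,KMT} is M\"obius invariant and leads to the same question on the sphere. In that setting Bobenko and Hoffmann \cite{BH} found explicit discrete analogues of quotients of Airy functions, but the only members of their family that are immersed on all of $\Lambda$ are the spirals. For orthogonal circle patterns on the {\em square} grid, Schramm \cite{Sch} showed that the entire patterns on the sphere form an infinite-dimensional family. We know of no earlier hexagonal example other than the spirals. Here we settle the question on the sphere by determining all packings. We make no claim that any of the new ones is planar.

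Put $\Delta_ku(v)=u(v+d_k)+u(v-d_k)-2u(v)$ and $p_k=\exp(-\Delta_ku)$. We shall see that packings modulo M\"obius maps correspond to solutions $u:\Lambda\to\R$, modulo affine functions, of
\begin{equation}\label{eq}
p_1+p_2+p_3=1.
\end{equation}
For $\tau=\exp(-u)$ this reads $\tau(v)^2=\sum_k\tau(v+d_k)\tau(v-d_k)$, which is the cube recurrence \cite{Mi,CS} for functions on $\Z^3$ with period $(1,1,1)$. The solutions will be described by functions
\begin{equation}\label{edrei}
f(z)=\sum_{n\ge0}h_nz^n=\exp(\gamma z)\prod_{i\ge1}\frac{1+\beta_iz}{1-\alpha_iz}
\end{equation}
such that
\begin{description}
\item[(f1)] $\gamma\ge0$, $\alpha_1\ge\alpha_2\ge\dots\ge0$, $\beta_1\ge\beta_2\ge\dots\ge0$ and $\sum(\alpha_i+\beta_i)<\infty$;
\item[(f2)] $f$ is not rational;
\item[(f3)] $\alpha_1\le1$ and $\beta_1<1$.
\end{description}
Let $Q=\{(x,y)\in\Z^2:x,y\ge0\}$ and $\Qo=\{(x,y)\in\Z^2:x,y\ge1\}$. With $h_n=0$ for $n<0$, put
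\begin{equation}\label{Uf}
U_f(x,y)=-\log\det(h_{x-i+j})_{i,j=1}^y,\qquad(x,y)\in Q.
\end{equation}
Under {\bf(f1)} and {\bf(f2)} this function is finite and vanishes on both axes (Proposition \ref{Qsol}).

A {\em datum} consists of lattice lines $\ell_1,\ell_2,\ell_3$, with $\ell_k$ parallel to $d_k$, and functions $f_1,f_2,f_3$ satisfying {\bf(f1)--(f3)}. Let $o_k$ be the common point of $\ell_k$ and $\ell_{k+1}$. The map $(x,y)\mapsto o_k+xd_k+yd_{k+1}$ takes $Q$ and $\Qo$ onto sectors $Q_k$ and $\Qo_k$, on which we use $(x,y)$ as coordinates. The three sectors $Q_k$ cover $\Lambda$ apart from the interior of the triangle formed by the lines, and $\Qo_k$ is disjoint from the other two. Define
$$W=U_{f_k}\ \mbox{ on }\Qo_k,\qquad W=0\ \mbox{ elsewhere}.$$
Let $N$ be the convex function given by $N(xd_k+yd_{k+1})=x+y$ for $x,y\ge0$ and all $k$. We say that $u$ {\em has this datum} if
\begin{equation}\label{asym}
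u(v)=W(v)+\kappa N(v)+L(v)+o(|v|)\quad\mbox{as }|v|\to\infty
\end{equation}
for some $\kappa\in\R$ and some linear function $L$. We will prove that every datum belongs to a solution of (\ref{eq}), unique up to an affine function. Conversely, if a solution $u$ is not quadratic, then exactly one of $u(v)$ and $u(-v)$ has a datum, and that datum is unique. This is Theorem \ref{main}.

The plan has parallels with Crooks's work on bistable fronts \cite{Cr}, which builds on \cite{FM,RTV}. There a general solution is compared with its own translates, and a monotone state is selected from its limit set by minimising a functional. The tools are sub- and supersolutions made by sliding the wave, a maximum principle near infinity, and a Harnack inequality on the remaining bounded set. Our problem has no time variable. In place of orbits we follow the curves on which the difference between $u$ and its translate by $d_1$ has a given slope in the direction $d_2$. These lead to half-lines along which (\ref{eq}) degenerates, and we select the $\ell_k$ among them by minimising a functional $\F$. The function $W$ then plays the part of the wave. No theorem of \cite{Cr} is used.

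Section 2 derives (\ref{eq}) and a conservation law for it. Section 3 studies the curves just mentioned, by a version of the classical length--area method. Existence and uniqueness for a given datum are proved in section 4, and section 5 shows that the list is complete. An Appendix contains the comparison principle, the facts we need about total positivity, and the sub- and supersolutions. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Properties of the equation}

Given a packing and an oriented edge $vv'$, apply a M\"obius map that makes $D_v=\{\operatorname{Im}z\ge0\}$ and $D_{v'}=\{\operatorname{Im}z\le-1\}$. The discs of the common neighbours to the left and right of $vv'$ then have diameter 1, and touch $\R$ at points $t_L$ and $t_R$. The {\em cross-ratio} of the edge is $\chi(vv')=t_R-t_L$. The map $z\mapsto-i-z$ shows that $\chi(vv')=\chi(v'v)$.

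A {\em flower} is a disc with six neighbours, consecutive ones tangent, satisfying {\bf(P2)}. The first lemma is a form of the equations in \cite{HS,KMT}. Its proof uses the standard description of horocycles by vectors \cite{Pe}.

\begin{lemma}\label{flower}
Numbers $\chi_i$, $i\in\Z/6\Z$, are the cross-ratios of the successive edges at the centre of a flower if and only if they are positive and
\begin{equation}\label{fl}
\chi_i\chi_{i+1}=\chi_{i+3}\chi_{i+4}\ \mbox{ for all }i,\qquad
\frac1{\chi_1\chi_2}+\frac1{\chi_2\chi_3}+\frac1{\chi_3\chi_4}=1.
\end{equation}
\end{lemma}

\proof Let the central disc be the upper half-plane. To $\pm(a,b)\in\R^2\setminus\{0\}$ assign the disc of diameter $a^{-2}$ that touches $\R$ from below at $b/a$; if $a=0$, assign $\{\operatorname{Im}z\le-b^2\}$. This assignment is equivariant under $SL_2(\R)$, and two such discs are tangent exactly when their vectors have determinant $\pm1$. Write $[i,j]=\det(\psi_i,\psi_j)$. A flower thus amounts to vectors $\psi_i$, $i\in\Z$, with
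$$\psi_{i+6}=-\psi_i,\qquad[i,i+1]=1,\qquad[i,j]>0\ \mbox{ for }i<j<i+6.$$
Normalising $\psi_i=(0,1)$ gives $\chi_i=[i-1,i+1]$, so $\psi_{i+1}=\chi_i\psi_i-\psi_{i-1}$. This recurrence gives
$$[0,2]=\chi_1,\qquad[0,3]=\chi_1\chi_2-1,\qquad[0,4]=\chi_1\chi_2\chi_3-\chi_1-\chi_3.$$
In a flower $[0,3]=[3,6]$ and $[0,4]=[4,6]=\chi_5$. These relations and their shifts give (\ref{fl}).

Conversely, let positive $\chi_i$ satisfy (\ref{fl}), which is invariant under shifts of the index. Define the $\psi_i$ by the recurrence, with $[0,1]=1$. Then $[0,2]>0$, $[0,3]>0$ and $[0,4]=\chi_5$. Also $[0,5]=\chi_4\chi_5-[0,3]=1$ and $[0,6]=\chi_5-\chi_5=0$, so $\psi_6=-\psi_0$. The same holds after any shift, and we obtain a flower. \qed

\begin{proposition}\label{corr}
Let $\tau=\exp(-u)$, and let $a,b$ denote the common neighbours of $v$ and $v'$. The formula
\begin{equation}\label{tau}
\chi(vv')=\frac{\tau(v)\tau(v')}{\tau(a)\tau(b)}
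\end{equation}
gives a bijection between packings modulo M\"obius maps and solutions of (\ref{eq}) modulo affine functions. The M\"obius images of Doyle spirals correspond to the quadratic solutions.
\end{proposition}

\proof Two ordered triples of mutually tangent discs are related by a unique M\"obius map. Given $\chi$ and the discs of one face, the discs of an adjacent face are determined. The triangulation is simply connected, so this continuation yields a packing exactly when it yields a flower at each vertex. Hence packings modulo M\"obius maps correspond to positive functions $\chi$ satisfying (\ref{fl}) at every vertex.

In the same way, (\ref{tau}) continues $\tau$ from face to face. Around a vertex $v$ the successive values obey $\tau_{i-1}\tau_{i+1}=\tau(v)\tau_i/\chi_i$, and therefore
$$\tau_{i-1}\tau_{i+2}=\tau(v)^2/(\chi_i\chi_{i+1}).$$
So the first condition in (\ref{fl}) says that $\tau_{i+6}=\tau_i$, and the second then becomes (\ref{eq}). The choice of $\tau$ on the first face accounts for the affine functions.

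Finally, $u$ is quadratic if and only if $\chi$ is invariant under translations. This is known to characterise the spirals \cite{BH}, for the following reason. If $\chi$ is invariant, the discs and interstices define a complex projective structure on a torus. Up to a M\"obius map, the developing map of such a structure is $z$ or $\exp(\mu z)$. So $\infty$ is omitted and translations act by similarities, which gives a Doyle spiral. The converse is clear. \qed

We now write $(x,y)$ for $xd_1+yd_2$ and draw $\Lambda$ as a square grid, so that $d_3=(-1,-1)$. It is convenient to treat (\ref{eq}) together with the equation satisfied by $U_f$. We therefore consider
\begin{equation}\label{eql}
p_1+p_2+\lambda p_3=1,\qquad\lambda\in\{0,1\}.
\end{equation}
A {\em cell} is a unit square of the grid. Attach to the cell, the horizontal edge and the vertical edge whose lower left point is $(x,y)$ the numbers
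$$X=\frac{\tau(x,y)\tau(x+1,y+1)}{\tau(x+1,y)\tau(x,y+1)},\quad
A=\frac{\tau(x,y-1)\tau(x+1,y+1)}{\tau(x,y)\tau(x+1,y)},\quad
B=\frac{\tau(x-1,y)\tau(x+1,y+1)}{\tau(x,y)\tau(x,y+1)}.$$
For a packing, $1/A$, $1/B$ and $X$ are the cross-ratios of the edges parallel to $d_1$, $d_2$ and $d_3$. At a given vertex, mark the north-east cell and the east and north edges with the sign $+$. Mark the south-west cell and the west and south edges with the sign $-$. Directly from the definitions,
\begin{equation}\label{id}
A^\pm=p_2X^\pm,\qquad B^\pm=p_1X^\pm,\qquad p_3=p_1p_2X^+X^-=A^+B^-=A^-B^+.
\end{equation}

The next lemma is a conservation law. Without the terms containing $p_3$, it is the rhombus rule of the quotient-difference algorithm \cite{Ru}.

\begin{lemma}\label{psi}
Let $u$ solve (\ref{eq}). There is a function $\Psi:\Lambda\to\R$ such that
\begin{equation}\label{dpsi}
\Psi(v)-\Psi(v+d_1)=A(v)+p_3(v)B(v+d_1),\qquad\Psi(v+d_2)-\Psi(v)=B(v)+p_3(v)A(v+d_2).
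\end{equation}
It satisfies $|\Psi(v-d_3)-\Psi(v)|\le X(v)$ and
\begin{equation}\label{psi2}
\textstyle\sum_kp_k\Delta_k(\Psi^2)\ge2p_3(1-p_3).
\end{equation}
\end{lemma}

\proof Consider the cell with corners $v$ and $v'=v+(1,1)$, and let primes denote values at $v'$. By (\ref{id}), its south, west, north and east sides carry the numbers $Xp_2$, $Xp_1$, $Xp_2'$ and $Xp_1'$. Also
$$p_3(v+d_1)A(v')=A(v)B(v+d_1)A(v')=A(v)p_3',$$
and likewise $p_3(v+d_2)B(v')=B(v)p_3'$. So the increments prescribed by (\ref{dpsi}), taken eastwards or northwards, are
$$\begin{array}{ll}
\mbox{south: }-X(p_2+p_3p_1'),\quad&\mbox{east: }X(p_1'+p_3'p_2),\\[1mm]
\mbox{west: }X(p_1+p_3p_2'),&\mbox{north: }-X(p_2'+p_3'p_1).
\end{array}$$
By (\ref{eq}), each of these two rows has sum $X(p_1p_1'-p_2p_2')$. Hence $\Psi$ exists, and this sum is its increment along the diagonal.

The south, west and diagonal increments, weighted by $p_1,p_2,p_3$, add up to zero. So do the north, east and diagonal increments weighted by $p_1',p_2',p_3'$. Thus $\sum p_k\Delta_k\Psi=0$ at every vertex. The left side of (\ref{psi2}) is therefore the weighted sum of the squares of the six increments at the vertex. It is at least $2p_1A^+A^-+2p_2B^+B^-=2p_3(p_1+p_2)$. \qed

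A solution of (\ref{eq}) is convex along every lattice line. Call a half-line $\{v+sd:s\ge0\}$, where $d=\pm d_k$, a {\em leg in the direction $d$} if the first differences of $u$ along it have a finite limit.

\begin{lemma}\label{sixty}
If $j\ne k$, a solution of (\ref{eq}) cannot have legs in both directions $d_j$ and $-d_k$.
\end{lemma}

\proof Suppose that it does. Let $o$ be the point where the two lines meet, and put $w(x,y)=u(o+xd_j-yd_k)$ on $Q$. Then $w\le C(1+x+y)$ on the axes. The segments $x+y=n$ lie on lattice lines, so this bound holds on $Q$ by convexity. Since $p_jp_k<\frac14$, the five-point Laplacian of $w$ exceeds 1.

Run simple random walk from $(1,1)$, and stop it at the time $T$ when it hits an axis. The expectation of $x+y$ is constant, so $\frac14\mathbb E\min(n,T)\le3C-w(1,1)$ for all $n$. Hence $\mathbb ET<\infty$, and the stopped walk converges in $L^2$. The martingale $xy$ then converges to 0 in $L^1$. This is impossible, because its mean is 1. \qed

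\section{Level lines}

In this section $u$ either solves (\ref{eql}) on $\Lambda$, or is defined on $Q$ and solves (\ref{eql}) on $\Qo$. A vertex is {\em interior} if the equation holds there.

Let $\xi>0$ be different from all values of $X$. An edge is {\em cut} if it separates two cells with values $X'<\xi<X''$. At an interior vertex put $r^\pm=X^\pm/\xi$. The {\em ratio} of an edge at this vertex is $r^+$ or $r^-$, according to the sign of the edge.

Orient each cut edge so that the smaller value is on its right. Then a horizontal cut edge points into a vertex exactly when its ratio there is less than 1. A vertical one does so exactly when its ratio exceeds 1. An interior vertex meets 0, 2 or 4 cut edges. If there are two, join them. If there are four, join west to north and east to south. In each case an incoming edge is joined to an outgoing one. The resulting maximal oriented paths are the {\em level lines}.

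Put $\eta=\lambda\xi^2$ and $g(b)=(1-b)/(1+\eta b)$. The function $g$ is a decreasing involution of $(0,1)$, with $|g'|\ge1/(1+\eta)$. For a cut edge $e$ with interior endpoints define
$$\omega(e)=\theta(e)=A/\xi\ \mbox{ if $e$ is horizontal},\qquad
\omega(e)=B/\xi,\ \ \theta(e)=g(\omega(e))\ \mbox{ if $e$ is vertical}.$$
Applying (\ref{id}) at the endpoint where the ratio is less than 1, we see that $\omega$ and $\theta$ lie in $(0,1)$. Put also $\delta(e)=1-X'/X''$, which does not depend on $\xi$.

\begin{lemma}\label{mono}
The function $\theta$ increases strictly along a level line. If $e_-,e,e_+$ are successive edges with interior endpoints, then
\begin{equation}\label{gain}
\theta(e_+)-\theta(e_-)\ge\frac{\omega(e)\delta(e)}{2(1+\eta)}.
\end{equation}
\end{lemma}

\proof Let the line pass from $e$ to $e'$ at a vertex where their ratios are $r$ and $r'$. Write $\rho(r)=1-\min(r,1/r)$. We claim that
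\begin{equation}\label{pass}
2(1+\eta)\big(\theta(e')-\theta(e)\big)\ge\omega(e)\rho(r)+\omega(e')\rho(r').
\end{equation}
Note that $\omega(e)=rp$, where $p=p_2$ if $e$ is horizontal and $p=p_1$ if it is vertical. Hence $p|1-r|\ge\omega(e)\rho(r)$, and similarly for $e'$.

If both edges are horizontal, then $r<1<r'$ and $\theta(e')-\theta(e)=p_2(1-r)+p_2(r'-1)$. If both are vertical, then $r>1>r'$ and $\omega(e)-\omega(e')=p_1(r-1)+p_1(1-r')$. Both cases give (\ref{pass}).

Suppose that the line turns. Let $a$ and $b$ be the values of $\omega$ on the horizontal and vertical edges, and put
$$\Theta=1-a-b-\eta ab=(1+\eta b)(g(b)-a).$$
If the horizontal edge comes first, both ratios are less than 1, and $\theta(e')-\theta(e)=\Theta/(1+\eta b)$. Otherwise both ratios exceed 1, and $\theta(e')-\theta(e)=-\Theta/(1+\eta b)$. We compute $\Theta$ from the equation $p_1+p_2+\eta r^+r^-p_1p_2=1$.

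If the two edges have opposite signs, with ratios $r_h$ (horizontal) and $r_v$ (vertical), then
$$\Theta=p_2(1-r_h)+p_1(1-r_v),$$
and (\ref{pass}) follows. If they have the same sign, then $r=r'$ and only two cut edges meet the vertex. So the other ratio $\bar r$ at the vertex lies on the opposite side of 1 from $r$, and
$$\Theta=(1-r)+\eta r^2p_1p_2(\bar r-1).$$
The two terms have the same sign, so $|\Theta|\ge|1-r|\ge\rho(r)$. This proves (\ref{pass}) in all cases.

The ratios of $e$ at its two ends are $X'/\xi$ and $X''/\xi$, and $\rho(X'/\xi)+\rho(X''/\xi)\ge\delta(e)$. Adding (\ref{pass}) at the two ends gives (\ref{gain}). \qed

In particular, no level line is closed. The next theorem identifies the limiting behaviour of the infinite ones.

\begin{theorem}\label{ends}
For almost every $\xi>0$, each level line that is infinite in the backward direction coincides eventually, in that direction, with a horizontal leg along which $A\to0$. Each level line that is infinite in the forward direction coincides eventually with a vertical leg.
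\end{theorem}

\proof For an edge $e$ with midpoint $(x,y)$ put $R(e)=2+|x|+|y|$ and
$$G(e)=\frac1{R^2\log^2R}+\frac1{(1+|x|)(1+|y|)\log^4R}.$$
Then $\sum_eG(e)<\infty$. For any $M$, the set of $\xi\in(0,M)$ for which a given edge $e$ is cut has measure at most $M\delta(e)$. Integrating in $\xi$, we find that for almost every $\xi$,
\begin{equation}\label{sard}
\sum_{e\ \mathrm{cut}}G(e)/\delta(e)<\infty.
\end{equation}
Fix such a $\xi$. Interchanging $x$ and $y$ reverses the level lines, so it suffices to treat the backward direction.

Let $e_0,e_1,\dots$ be successive edges in backward order, all with interior endpoints. The numbers $\theta_n=\theta(e_n)$ decrease. If $e_n$ is vertical, then $\omega(e_n)\ge g(\theta_0)>0$. So (\ref{gain}) gives
$$\delta(e_n)\le C(\theta_{n-1}-\theta_{n+1})\ \mbox{ for vertical }e_n,\qquad
\delta(e_n)\le C(\theta_{n-1}-\theta_{n+1})/\theta_n\ \mbox{ for all }e_n.$$
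For $j\ge0$, let $J_j$ be the set of $e_n$, $n\ge1$, with $2^{-j-1}<\theta_{n-1}\le2^{-j}$. Let $J_j'$ consist of its vertical members. We have $\theta_n>2^{-j-1}$ for every $e_n\in J_j$ except possibly the last, and $\delta\le1$. Summing the telescoping bounds yields $\sum_{J_j}\delta\le C$ and $\sum_{J_j'}\delta\le C2^{-j}$. By (\ref{sard}) and the Cauchy--Schwarz inequality, there are finite numbers $\varepsilon_j\to0$ such that
\begin{equation}\label{cs}
\sum_{J_j}\sqrt G\le\varepsilon_j,\qquad\sum_{J_j'}\sqrt G\le2^{-j/2}\varepsilon_j.
\end{equation}

We use the first term of $G$ first. The edges are distinct, so $R(e_n)\to\infty$, and $R$ changes by at most 1 at each step. Hence
$$\log\log R(e_m)\le C+\sum_{n\le m}\sqrt{G(e_n)}.$$
It follows that every $J_j$ is finite. Moreover, the largest value $R_j$ of $R$ on $\{e_0\}\cup J_0\cup\dots\cup J_j$ satisfies $\log\log R_j=o(j)$.

Next let $H_j$ and $V_j$ be $R(e_0)+1$ plus the number of horizontal and of vertical edges, respectively, in $J_0\cup\dots\cup J_j$. On these edges $1+|x|\le H_j$ and $1+|y|\le V_j$. The second term of $G$ and (\ref{cs}) give
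$$H_j-H_{j-1}\le K_j\sqrt{H_jV_j},\qquad V_j-V_{j-1}\le2^{-j/2}K_j\sqrt{H_jV_j},$$
where $K_j=C\log^2R_j=2^{o(j)}$. The first inequality implies $\sqrt{H_j}-\sqrt{H_{j-1}}\le K_j\sqrt{V_j}$, and summation gives $H_j\le2^{o(j)}V_j$. The second then gives $V_j-V_{j-1}\le2^{-j/3}V_j$ for large $j$. Thus $V_j$ is bounded and $H_j\le2^{o(j)}$.

Consequently the path is eventually a horizontal half-line, and $\sum\theta_n<\infty$. At the vertex between two horizontal edges $e_n$ and $e_{n+1}$, the ratios are $r'>1$ and $r<1$ respectively, and $\theta_n=r'p_2$. Therefore
$$1-p_1=p_2+\eta rr'p_1p_2\le(1+\eta)\theta_n.$$
So $\Delta_1u=-\log p_1$ is summable along the half-line, which is thus a leg. Also $A=\xi\theta_n\to0$ along it. \qed

\begin{lemma}\label{quad}
Let $u:Q\to\R$ solve (\ref{eql}) on $\Qo$, and let both axes be legs. Suppose that a bounded function $\Psi$ on $Q$ satisfies
$$\Psi(v)-\Psi(v+d_1)\ge A(v),\qquad\Psi(v+d_2)-\Psi(v)\ge B(v)$$
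on all edges that meet $\Qo$. Then $p_3$ is summable along each row and each column of $\Qo$, and $X(x,y)\to0$ as $\min(x,y)\to\infty$.
\end{lemma}

\proof Let $M$ bound the oscillation of $\Psi$. Then the sum of $A$ along a row, and of $B$ along a column, is at most $M$. By (\ref{id}), $p_3\le M\min(A^+,B^+)$, which proves the first assertion.

Following $\Psi$ along a staircase shows that the sum of $A^++B^+$ over the interior vertices with $x+y=n$ is at most $M$. If $\lambda p_3\le\frac12$, then $A^++B^+=(1-\lambda p_3)X^+\ge\frac12X^+$. Otherwise $A^+\ge1/(2M)$. So for each $\xi>0$,
\begin{equation}\label{count}
\mbox{the number of cells with $x+y=n$ and $X>\xi$ is bounded independently of $n$.}
\end{equation}

The first differences of $u$ converge on the row $y=0$ and increase on the row $y=1$. Hence $X(x,0)$ has a finite limit, and so has $X(0,y)$. Take $\xi$ as in Theorem \ref{ends} and different from these limits. Then only finitely many level lines reach the axes. Each infinite end of a level line borders a half-row or half-column of cells with $X>\xi$, so by (\ref{count}) there are finitely many such ends.

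There are thus finitely many level lines, each lying within a bounded distance of the axes. For large $K$, the difference $X-\xi$ has one sign on all cells with $x,y\ge K$. By (\ref{count}) this sign is negative. Since $\xi$ may be arbitrarily small, the lemma is proved. \qed

\section{Existence and uniqueness for a given datum}

Let $u$ solve (\ref{eq}), and let $\ell$ be a lattice line parallel to $d_k$. Define
$$\F(\ell)=\lim_{s\to+\infty}u(v+sd_k)/s\in(-\infty,\infty],\qquad v\in\ell.$$
Since $u$ is convex in the direction $d_{k+1}$, the function $n\mapsto\F(\ell+nd_{k+1})$ is convex. Call $\ell$ {\em distinguished} if
\begin{equation}\label{dist}
\F(\ell-d_{k+1})>\F(\ell)\quad\mbox{and}\quad\F(\ell+d_{k+1})\ge\F(\ell).
\end{equation}
This says that $\ell$ is the first line in its direction at which $\F$ attains a finite minimum. There is at most one such line for each $k$.

\begin{lemma}\label{distlem}
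Let $u$ solve (\ref{eq}).
\begin{itemize}
\item[(i)] Let $\ell$ be distinguished and parallel to $d_k$, and let $v\in\ell$. Then $p_j(v+sd_k)\le\exp(-cs)$ for $j\ne k$ and large $s$, and $u(v+sd_k)-s\F(\ell)$ is bounded for $s\ge0$.
\item[(ii)] If $u$ has a datum, then its lines $\ell_k$ are distinguished, and $u$ has no other datum.
\end{itemize}
\end{lemma}

\proof (i) For $j\ne k$,
$$s^{-1}\Delta_ju(v+sd_k)\to\F(\ell+d_{k+1})+\F(\ell-d_{k+1})-2\F(\ell)\in(0,\infty].$$
So $p_j$ decays exponentially. By (\ref{eq}), so does $\Delta_ku$.

(ii) By (\ref{asym}), $\F(\ell_k)=\kappa+L(d_k)$. By Proposition \ref{Qsol},
\begin{equation}\label{ab}
\F(\ell_k+d_{k+1})-\F(\ell_k)=-\log\alpha_1(f_k),\qquad\F(\ell_k-d_{k+1})-\F(\ell_k)=-\log\beta_1(f_{k-1}).
\end{equation}
Thus {\bf(f3)} gives (\ref{dist}), and the lines are determined by $u$. On $Q_k$ we have
$$U_{f_k}=u-x\F(\ell_k)-y\F(\ell_{k+1})+o(x+y).$$
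Two candidates $U,\tilde U$ for $U_{f_k}$ therefore differ by $o(x+y)$. Both vanish on the axes and solve (\ref{eql}) with $\lambda=0$. Theorem \ref{comp}, applied on large triangles, gives $|U-\tilde U|\le\varepsilon(x+y)$ for every $\varepsilon>0$. So $U_{f_k}$ is determined, and its row $y=1$ determines $f_k$. \qed

Fix a datum for the rest of this section. Let $\Gamma_k=\{o_k+sd_k:s\ge s_0\}$, where $s_0\ge2$ is so large that $\Gamma_k\subset Q_k\cap Q_{k-1}$. On $\Gamma_k$, the function $x+y$ of the sector $Q_k$ equals $s$, and that of $Q_{k-1}$ equals $s$ plus a constant. The sets $\Qo_k$ and $\Gamma_k$ cover all but finitely many points of $\Lambda$.

\begin{theorem}\label{exist}
Equation (\ref{eq}) has a solution with the given datum.
\end{theorem}

\proof Theorem \ref{barriers} (Appendix) provides functions $\sub_\kappa$ and $\super_\kappa$ that are sub- and supersolutions outside a finite set. The value of $\kappa$ is not known in advance, and our first task is to bound it.

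Let $K_0$ be the exceptional set for $\kappa=0$, and put $P=\sum_{z\in K_0}N(\cdot-z)$. Then $P=|K_0|N+O(1)$. Also $\Delta_kP\ge0$ everywhere and $\Delta_kP\ge3$ on $K_0$. For large $m$, the functions $\sub_0+mP$ and $\super_0-mP$ are therefore a subsolution and a supersolution on all of $\Lambda$.

Put $\kappa_1=m|K_0|$ and $\Omega_R=\{N<R\}$. On $\partial\Omega_R$ we have $N=R+O(1)$, and so
$$\sub_0+mP-\kappa_1R-C\le W\le\super_0-mP+\kappa_1R+C.$$
By Theorem \ref{comp}, there is a solution $w_R$ on $\Omega_R$ that lies between these two functions and equals $W$ on $\partial\Omega_R$. Put $u_R=w_R-w_R(0)$ and $\kappa_R=-w_R(0)/R$. For large $R$,
$$|\kappa_R|\le\kappa_1+1,\qquad u_R(0)=0,\qquad u_R=W+\kappa_RN+O(1)\ \mbox{ on }\partial\Omega_R.$$

Now use Theorem \ref{barriers} with $\kappa_0=\kappa_1+1$. Enlarge its exceptional set $K$ so that it is connected and contains 0. Comparison on $\Omega_R\setminus K$ gives
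\begin{equation}\label{trap}
\sub_{\kappa_R}-C+\min_Ku_R\le u_R\le\super_{\kappa_R}+C+\max_Ku_R\quad\mbox{on }\Omega_R,
\end{equation}
with $C$ independent of $R$.

It remains to bound $u_R$ on $K$, which we do by a Harnack inequality. By (\ref{trap}), there is $C'$ independent of $R$ such that $\zeta=\max_Ku_R+C'-u_R$ is non-negative on $K\cup\partial K$. Since $\Delta_k\zeta<0$, we have $\zeta(v\pm d_k)\le2\zeta(v)$ for $v\in K$. At some point of $K$ we have $\zeta=C'$, so $\zeta\le2^{|K|}C'$ on $K$. Since $u_R(0)=0$, this bounds $u_R$ on $K$ independently of $R$.

By (\ref{trap}), along a subsequence $\kappa_R\to\kappa$ and $u_R\to u$ pointwise. The limit solves (\ref{eq}) and satisfies $\sub_\kappa-C\le u\le\super_\kappa+C$. This gives (\ref{asym}). \qed

\begin{theorem}\label{unique}
Two solutions of (\ref{eq}) with the same datum differ by an affine function.
\end{theorem}

\proof After subtracting linear functions, we may assume that the difference $w$ of the solutions equals $\kappa'N+o(|v|)$ for some $\kappa'$. By (\ref{lin}), $\mathcal Mw:=\sum_ja_j\Delta_jw=0$, where $a_j>0$ lies between the values of $p_j$ for the two solutions. So $w$ is constant if it attains a maximum or a minimum. This forces $\kappa'=0$.

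Let $\varphi(n)=n+\sqrt n$. Define $\Phi=\varphi(x+y)$ on each $\Qo_k$, $\Phi=\varphi(s)-C$ on each $\Gamma_k$, and $\Phi=0$ elsewhere. Here $C$ is so large that the value on $\Gamma_k$ is below the values given by the formulae of the two adjacent sectors. Since $\varphi$ is strictly concave, $\mathcal M\Phi<0$ at all but finitely many points of $\Qo_k$.

Far out on $\Gamma_k$, we have $\Delta_k\Phi\le-cs^{-3/2}$, and the other two second differences are bounded. By Lemma \ref{distlem}, $a_k\to1$ there, while the other two coefficients decay exponentially. Hence $\mathcal M\Phi<0$ outside a finite set $K$.

For $\varepsilon>0$, the function $w-\varepsilon\Phi$ tends to $-\infty$. It satisfies $\mathcal M(w-\varepsilon\Phi)>0$ outside $K$, so its maximum is attained in $K$. Letting $\varepsilon\to0$, we find that $w$ attains its maximum. So $w$ is constant. \qed

\section{Classification of general solutions}

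\begin{lemma}\label{three}
Let $u$ be a solution of (\ref{eq}) that is not quadratic. There is a sign $\sigma$ such that $u$ has legs in all three directions $\sigma d_k$, and in none of the directions $-\sigma d_k$.
\end{lemma}

\proof The cross-ratios of the edges in some direction are not constant. After a rotation we may assume that $X$ is not constant. Choose $\xi$ as in Theorem \ref{ends} between the values of $X$ on two adjacent cells. There is then a level line, and it is infinite in both directions. It yields legs parallel to $d_1$ and to $d_2$.

Along the first leg $A\to0$, so the cross-ratios $1/A$ of the edges parallel to $d_1$ are not constant. The rotated argument yields a leg parallel to $d_3$. Lemma \ref{sixty} shows that all legs have the same sign. \qed

Replacing $u(v)$ by $u(-v)$ if necessary, we assume in the next two results that $\sigma=+$.

\begin{lemma}\label{minim}
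Let $u$ solve (\ref{eq}) and have legs in the directions $d_1,d_2,d_3$.
\begin{itemize}
\item[(i)] If the origin is chosen so that both axes of $Q$ are legs, then the function $\Psi$ of Lemma \ref{psi} is bounded on $Q$. So Lemma \ref{quad} applies.
\item[(ii)] There is a distinguished line parallel to each $d_k$.
\end{itemize}
\end{lemma}

\proof (i) By the proof of Lemma \ref{psi},
$$0\le\Psi(x,0)-\Psi(x+1,0)\le X(x,0)\big(1-p_1(x,0)\big).$$
Since the axis is a leg, $X(x,0)$ is bounded and $1-p_1(x,0)$ is summable. So $\Psi$ is bounded on this axis, and likewise on the other. On $Q$ we have $\Psi(x,0)\le\Psi(x,y)\le\Psi(0,y)$ by (\ref{dpsi}).

(ii) Choose the origin as in (i), and write $\F(y)$ for the value of $\F$ on the row $y$. Then $\F(0)$ is finite. If $\F(y)$ is finite for all $y\ge0$, then by Lemma \ref{quad},
$$\exp\big(\F(y)-\F(y+1)\big)=\lim_{x\to\infty}X(x,y)\to0\quad\mbox{as }y\to\infty.$$
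Otherwise convexity gives $\F(y)=\infty$ for all large $y$. In both cases $\F(y)\to\infty$ as $y\to+\infty$. The reflection that interchanges $d_2$ and $d_3$ gives the same conclusion as $y\to-\infty$. So $\F$ attains its minimum, and the lowest minimising row is distinguished. The other directions follow by rotation. \qed

\begin{theorem}\label{shadow}
A solution of (\ref{eq}) with legs in the directions $d_1,d_2,d_3$ has a datum.
\end{theorem}

\proof Let $\ell_k$ be the distinguished lines. Consider the sector $Q_1$, and identify it with $Q$. By Lemma \ref{distlem} (i), the function $\hat u=u-x\F(\ell_1)-y\F(\ell_2)$ is bounded on the axes. We shall find a solution of (\ref{eql}) with $\lambda=0$ that is close to $\hat u$. Since $p_1+p_2<1$, the function $\hat u$ is a subsolution of that equation.

To construct a supersolution, put $\mathcal L=p_1\Delta_1+p_2\Delta_2$. By Lemma \ref{minim}, $|\Psi|\le M$ on $Q$ for some $M$. By Lemma \ref{psi}, on $\Qo$,
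$$\mathcal L(\Psi^2)\ge p_3\big[2(1-p_3)-\Delta_3(\Psi^2)\big],\qquad|\Delta_3(\Psi^2)|\le2M(X^++X^-).$$
Also $p_3\le X^+X^-$. So by Lemma \ref{quad} there is $K$ such that the square bracket is at least 1 when $x,y>K$. Everywhere it is at least $-2M^2$. Define
$$\epsilon=(2M^2+1)\frac{p_3}{1-p_3}\ \mbox{ where }\min(x,y)\le K,\qquad\epsilon=0\ \mbox{ elsewhere in }\Qo.$$
This function is summable, again by Lemma \ref{quad}. Let $\phi_\epsilon$ be as in (\ref{phi}), and put $Y=\Psi^2+\phi_\epsilon$. Then $Y$ is bounded above, $Y=o(x+y)$, and $\mathcal LY\ge p_3$. Hence
$$p_1\exp(\Delta_1Y)+p_2\exp(\Delta_2Y)\ge p_1+p_2+\mathcal LY\ge1.$$
Thus $\hat u-Y$ is a supersolution for $\lambda=0$.

For large $C$, Theorem \ref{comp} (ii) gives a solution $U$ for $\lambda=0$ that vanishes on the axes and satisfies
$$\hat u-C\le U\le\hat u-Y+C.$$
By Proposition \ref{Qsol}, $U=U_{f_1}$ for some $f_1$ satisfying {\bf(f1)} and {\bf(f2)}. The other sectors are treated in the same way, so
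$$u=U_{f_k}+x\F(\ell_k)+y\F(\ell_{k+1})+o(x+y)\quad\mbox{on }Q_k.$$
This implies (\ref{ab}), and so (\ref{dist}) gives {\bf(f3)}. Let $\kappa$ be the mean of the three numbers $\F(\ell_k)$. Since $d_1+d_2+d_3=0$, there is a linear function $L$ with $L(d_k)=\F(\ell_k)-\kappa$ for all $k$. With these choices (\ref{asym}) holds. \qed

We can now state the classification.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] For each sign $\sigma$ and each datum $(\ell_1,\ell_2,\ell_3;f_1,f_2,f_3)$, there is a packing whose solution $u$ is such that $v\mapsto u(\sigma v)$ has this datum. It is unique up to M\"obius maps.
\item[(ii)] Different pairs consisting of a sign and a datum give packings that are not M\"obius equivalent. None of them is a M\"obius image of a Doyle spiral.
\item[(iii)] Every packing satisfying {\bf(P1)} and {\bf(P2)} is either a M\"obius image of a Doyle spiral or one of the packings in {\rm(i)}.
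\end{itemize}
\end{theorem}

\proof We use Proposition \ref{corr} throughout. Part (i) follows from Theorems \ref{exist} and \ref{unique}. A solution with a datum has legs in the directions $d_k$. It is therefore not quadratic, since a quadratic solution has constant positive second differences. Its sign is determined by Lemma \ref{three} and its datum by Lemma \ref{distlem} (ii). This proves (ii). Part (iii) follows from Lemma \ref{three} and Theorem \ref{shadow}. \qed

\noindent{\bf Remark.} The simplest new packings come from three lines through the origin and $f_k(z)=\exp(\gamma_kz)$, where $\gamma_1,\gamma_2,\gamma_3>0$ are arbitrary. The determinant in (\ref{Uf}) is then $\gamma_k^{xy}\prod_{j=0}^{y-1}j!/(x+j)!$.

\medskip
The classification also gives a criterion for rigidity. Its last assertion extends to the sphere a result of \cite{HZ} for the plane.

\begin{corollary}
Suppose that in a packing the cross-ratios of the edges in one lattice direction are bounded above, or are bounded away from zero. Then the packing is a M\"obius image of a Doyle spiral. In particular, this holds if the discs of each flower have disjoint interiors.
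\end{corollary}

\proof Consider any other packing. By symmetry we may assume that $\sigma=+$ and that the axes of $Q$ are legs. By Lemmas \ref{minim} and \ref{quad}, $\inf X=0$. Also $A(x,0)=p_2(x,0)X(x,0)\to0$, so $\sup1/A=\infty$. By rotation, both statements hold for the cross-ratios in each of the three directions. For the last assertion, note that $\chi(vv')\ge1$ whenever the discs of the two common neighbours of $v$ and $v'$ have disjoint interiors. \qed

\appendix
\section{Appendix}

\noindent{\bf Comparison principle}\\[2mm]
For $\Omega\subset\Lambda$, let $\partial\Omega$ be the set of points outside $\Omega$ that have a neighbour in $\Omega$. Put $\mathcal N(u)=1-p_1-p_2-\lambda p_3$. Call $u$ a {\em subsolution} where $\mathcal N(u)\ge0$, and a {\em supersolution} where $\mathcal N(u)\le0$. Raising the values of $u$ at the neighbours of $v$ does not decrease $\mathcal N(u)(v)$. By the mean value theorem,
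\begin{equation}\label{lin}
\mathcal N(u)-\mathcal N(\tilde u)=(a_1\Delta_1+a_2\Delta_2+\lambda a_3\Delta_3)(u-\tilde u),
\end{equation}
where $a_k$ lies between the values of $p_k$ for $u$ and for $\tilde u$.

\begin{theorem}\label{comp}
Let $\underline u$ be a subsolution and $\overline u$ a supersolution on $\Omega$.
\begin{itemize}
\item[(i)] If $\Omega$ is finite and $\underline u\le\overline u$ on $\partial\Omega$, then $\underline u\le\overline u$ on $\Omega$.
\item[(ii)] Let $\Omega$ be arbitrary. If $\underline u\le\overline u$ on $\Omega$ and $\underline u\le b\le\overline u$ on $\partial\Omega$, then there is a solution on $\Omega$ that lies between $\underline u$ and $\overline u$ and has boundary values $b$.
\end{itemize}
\end{theorem}

\proof (i) By (\ref{lin}), a positive maximum of $\underline u-\overline u$ in $\Omega$ would propagate in the direction $d_1$ to $\partial\Omega$.

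(ii) This is Perron's method. Consider the subsolutions that lie below $\overline u$ and have boundary values $b$. One of them is $\underline u$ with its boundary values raised to $b$. Their pointwise supremum $u$ is again such a subsolution. If $\mathcal N(u)(v)>0$, then $u(v)<\overline u(v)$, and $u(v)$ could be raised slightly. So $u$ is a solution. \qed

\noindent{\bf Toeplitz determinants}\\[2mm]
A matrix is {\em totally non-negative} if all its minors are non-negative. We use two classical theorems. The first is due to Aissen, Schoenberg and Whitney \cite{ASW} and Edrei \cite{Ed}, and was found again by Thoma \cite{Th}. The second is due to Cryer \cite{Cry}.

\begin{theorem}\label{classical}
\begin{itemize}
\item[(i)] Let $h_0=1$ and $h_n=0$ for $n<0$. The matrix $(h_{j-i})$ is totally non-negative if and only if $\sum h_nz^n$ has the form (\ref{edrei}) with {\bf(f1)}.
\item[(ii)] A finite upper triangular matrix is totally non-negative if, for every $y$, each minor formed from the first $y$ rows and $y$ consecutive columns is positive.
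\end{itemize}
\end{theorem}

For any sequence $(h_n)_{n\in\Z}$, put $T(x,y)=\det(h_{x-i+j})_{i,j=1}^y$ and $T(x,0)=1$. The Desnanot--Jacobi identity gives
\begin{equation}\label{DJ}
T(x,y)^2=T(x+1,y)T(x-1,y)+T(x,y+1)T(x,y-1),\qquad y\ge1.
\end{equation}

\begin{proposition}\label{Qsol}
The functions on $Q$ that vanish on the axes and solve (\ref{eql}) with $\lambda=0$ on $\Qo$ are exactly the $U_f$ for which $f$ satisfies {\bf(f1)} and {\bf(f2)}. Moreover,
$$U_f(x,1)/x\to-\log\alpha_1,\qquad U_f(1,y)/y\to-\log\beta_1,$$
where $-\log0=\infty$.
\end{proposition}

\proof Let $f$ satisfy {\bf(f1)} and {\bf(f2)}. By the Cauchy--Binet formula and Theorem \ref{classical} (i), removing factors from (\ref{edrei}) cannot increase $T(x,y)$. Keeping only $y$ of the poles, or $x$ of the zeros, or the exponential, we obtain
$$T(x,y)\ge\max\Big\{(\alpha_1\cdots\alpha_y)^x,\ (\beta_1\cdots\beta_x)^y,\ \gamma^{xy}\prod_{j=0}^{y-1}\frac{j!}{(x+j)!}\Big\}.$$
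This is positive by {\bf(f2)}. Clearly $T=1$ on the axes, and (\ref{DJ}) is the required equation.

Conversely, given a solution $U$, put $h_x=\exp(-U(x,1))$ for $x\ge0$ and $h_x=0$ for $x<0$. Induction on $y$ in (\ref{DJ}) shows that $T=\exp(-U)>0$ on $Q$. Theorem \ref{classical} gives {\bf(f1)}. If $f$ were rational, its coefficients would eventually satisfy a linear recurrence, and some $T(x,y)$ would vanish. So {\bf(f2)} holds.

The sequences $T(x,1)$ and $T(1,y)$ are the Taylor coefficients of $f(z)$ and $1/f(-z)$. These series have radii of convergence $1/\alpha_1$ and $1/\beta_1$. The stated limits exist because $U_f$ is convex along rows and columns. \qed

\noindent{\bf Sub- and supersolutions}\\[2mm]
Let $\epsilon\ge0$ be a summable function on $\Qo$, and let $\epsilon_n$ be its sum over $x+y=n$. Put
\begin{equation}\label{phi}
\phi_\epsilon(x,y)=-\sum_n\epsilon_n\min(n,x+y).
\end{equation}
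Then $\phi_\epsilon\le0$, $\phi_\epsilon=o(x+y)$, and $\Delta_k\phi_\epsilon\ge\epsilon$ on $\Qo$ for $k=1,2,3$.

The function $U_f$ is a supersolution of (\ref{eq}), since it has $p_1+p_2=1$. To obtain a subsolution we slide $U_f$ along a one-parameter family of exact solutions of the equation with $\lambda=0$, and take an envelope. The family is given by the classical Toda flow.

\begin{lemma}\label{sublem}
Let $f$ satisfy {\bf(f1)} and {\bf(f2)}. There is a function $\underline U_f$ on $Q$ that is a subsolution of (\ref{eq}) on $\Qo$, and such that $\underline U_f-U_f$ is bounded above and is $o(x+y)$.
\end{lemma}

\proof For $t\ge0$ and $n\in\Z$ put $h_n(t)=\sum_{j\ge0}h_{n+j}t^j/j!$, and let $T_t$ be the corresponding determinants. The matrix $(h_{j-i}(t))$ is the product of the Toeplitz matrix of $f$ and the transpose of that of $\exp(tz)$. By the Cauchy--Binet formula, $T_t(x,y)$ is a power series in $t$ with non-negative coefficients, for all $x\in\Z$ and $y\ge0$. In particular $T_t\ge T_0>0$ on $Q$. Put
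$$U_t=-\log T_t,\qquad\Psi_t=\partial_t\log T_t\ge0\qquad\mbox{on }Q.$$
By (\ref{DJ}), $U_t$ solves (\ref{eql}) with $\lambda=0$ on $\Qo$.

Since $\partial_th_n=h_{n+1}$, the determinant $T_t(x,y)$ is the Wronskian $\Wr(h_x,h_{x-1},\dots,h_{x-y+1})$. For functions $a,b$ and a list of functions $F$, Jacobi's identity states that
$$\Wr(F)\Wr(a,b,F)=\Wr\big(\Wr(a,F),\Wr(b,F)\big).$$
Apply it first with $a=h_{x+1}$, $b=h_{x-y+1}$, $F=(h_x,\dots,h_{x-y+2})$, and then with $a=1$, $b=h_x$, $F=(h_{x-1},\dots,h_{x-y})$. With $A$ and $B$ computed from $U_t$, this gives
\begin{equation}\label{toda1}
\Psi_t(v)-\Psi_t(v+d_1)=A(v),\qquad\Psi_t(v+d_2)-\Psi_t(v)=B(v)
\end{equation}
on the edges that meet $\Qo$. Next, $(-1)^{y(y-1)/2}T_t(x,y)$ is the Hankel determinant of the derivatives of $h_{x-y+1}$. The Desnanot--Jacobi identity for it gives
$$T_t\,\partial_t^2T_t-(\partial_tT_t)^2=-T_t(x+1,y+1)T_t(x-1,y-1)\le0,\qquad y\ge1.$$
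So $U_t(v)$ is convex in $t$ for each $v\in Q$. Since $\Psi_0(0,y)=h_1$ for $y\ge1$, this and (\ref{toda1}) yield
\begin{equation}\label{toda2}
0\le\Psi_t\le\Psi_0\le h_1\quad\mbox{on }Q.
\end{equation}

Let $t_0=2h_1+1$ and define
$$V(v)=\max_{t\ge0}\big\{U_t(v)-\tfrac14(t-t_0)^2\big\}.$$
By (\ref{toda2}), the maximum is attained at some $t\in[1,t_0]$, and there $t=t_0-2\Psi_t(v)$. Also $|U_t-U_f|\le h_1t_0$ on $Q$, so $V-U_f$ is bounded.

Fix $v\in\Qo$ and its maximiser $t$. For a neighbour $v'$, use the time $t_0-2\Psi_t(v')>0$ in the definition of $V(v')$. Convexity in time gives
$$V(v')\ge U_t(v')-\tfrac14(t-t_0)^2+\big(\Psi_t(v')-\Psi_t(v)\big)^2.$$
Let $p_k,A^\pm,B^\pm,X^\pm$ be computed from $U_t$ at $v$. By (\ref{toda1}),
\begin{equation}\label{env}
\sum_k\exp(-\Delta_kV(v))\le p_1\exp(-2A^+A^-)+p_2\exp(-2B^+B^-)+p_3.
\end{equation}
The right side is always at most $1+p_3$. If $X^+X^-\le\frac12$, it is at most
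$$1-p_1A^+A^--p_2B^+B^-+p_3=1,$$
by (\ref{id}) and the inequality $\exp(-s)\le1-s/2$ on $[0,1]$.

Since $|U_t-U_f|\le h_1t_0$, the numbers $X^\pm$ and $p_3$ are within a constant factor of those for $U_f$. Lemma \ref{quad} applies to $U_f$ and $\Psi_0$. So the right side of (\ref{env}) is at most 1 outside finitely many rows and columns. Everywhere it is at most $1+\epsilon(v)$, for a summable function $\epsilon\ge0$. Adding $\phi_\epsilon$ to $V$ multiplies each term on the left by a factor at most $\exp(-\epsilon)$. Hence $\underline U_f=V+\phi_\epsilon$ has the required properties. \qed

\begin{theorem}\label{barriers}
Fix a datum and $\kappa_0\ge0$. There are a finite set $K$ and functions $\sub_\kappa$, $\super_\kappa$ on $\Lambda$, continuous in $\kappa\in[-\kappa_0,\kappa_0]$, such that $\sub_\kappa$ is a subsolution and $\super_\kappa$ is a supersolution of (\ref{eq}) outside $K$. Uniformly in $\kappa$,
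$$\super_\kappa=W+\kappa N+O(1),\qquad W+\kappa N-o(|v|)\le\sub_\kappa\le W+\kappa N+O(1).$$
\end{theorem}

\proof With $\Gamma_k$ as in section 4, define
$$\super_\kappa=\begin{cases}U_{f_k}+\kappa(x+y)&\mbox{on }\Qo_k,\\ \kappa s-C&\mbox{on }\Gamma_k,\end{cases}
\qquad
\sub_\kappa=\begin{cases}\underline U_{f_k}+\kappa(x+y)&\mbox{on }\Qo_k,\\ \kappa s+C+1/s&\mbox{on }\Gamma_k,\end{cases}$$
and let both vanish at the finitely many remaining points. Choose $C$ so large that on $\Gamma_k$ the function $\super_\kappa$ is below, and $\sub_\kappa$ is above, the values given by the formulae of both adjacent sectors. The required inequalities then hold at all but finitely many points of each $\Qo_k$, because $\mathcal N$ is monotone in the neighbouring values.

On $\Gamma_k$, for $s>s_0$, we have $\Delta_k\super_\kappa=0$. So $\super_\kappa$ is a supersolution there. At the same points $\Delta_k\sub_\kappa\ge2s^{-3}$. For $j\ne k$ and large $s$, the difference $\Delta_j\sub_\kappa$ involves one point of the row $y=1$ of $Q_k$ and one point of the column $x=1$ of $Q_{k-1}$. By Proposition \ref{Qsol} and {\bf(f3)},
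$$s^{-1}\Delta_j\sub_\kappa\to-\log\alpha_1(f_k)-\log\beta_1(f_{k-1})\in(0,\infty],$$
uniformly in $\kappa$. Hence for large $s$,
$$\textstyle\sum_j\exp(-\Delta_j\sub_\kappa)\le\exp(-2s^{-3})+2\exp(-cs)\le1.$$
The asymptotic bounds follow from Lemma \ref{sublem}, since $N=x+y+O(1)$ on $Q_k$. \qed

\end{document}
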